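\documentclass[11pt]{article}
\usepackage{geometry}
\usepackage[utf8]{inputenc}
\usepackage{amsthm,amssymb,mathtools,enumitem,hyperref}

\theoremstyle{plain}
\newtheorem{theo}{Theorem}
\newtheorem{lem}[theo]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[theo]{Definition}

\newcommand{\case}[1]{\item[\itshape\mdseries Case #1:]}
\newcommand{\step}[1]{\item[\itshape\mdseries Step #1:]}
\newcommand{\CA}{\mathcal A}
\newcommand{\CP}{\mathcal P}
\newcommand{\CQ}{\mathcal Q}
\DeclareMathOperator{\sym}{Sym}
\DeclareMathOperator{\aut}{Aut}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\supp}{supp}

\begin{document}

\title{A polynomial-time isomorphism test for graphs with an excluded vertex-minor}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We show that for every graph $K$, isomorphism of graphs that do not have $K$ as a vertex-minor can be tested in polynomial time. This was known when $K$ is a circle graph, that is, for classes of bounded rank width (Grohe and Schweitzer, FOCS 2015). The result is the dense counterpart of Ponomarenko's theorem on excluded minors, and it needs no structure theorem for vertex-minors. Our algorithm refines a vertex partition by the Weisfeiler--Leman algorithm and by eigenspaces of small dimension, and it tracks the possible actions on the classes with Luks's group theoretic techniques. We prove that once the refinement stops, complementing the dense pairs of classes disconnects the graph.

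The same decomposition shows that, up to finitely many exceptions depending on $K$, the composition factors of the automorphism groups are cyclic or alternating. Both results also hold for classes that exclude an induced minor and a complete bipartite subgraph, which include all proper minor-closed classes.
\end{abstract}

\section{Introduction}

No polynomial-time algorithm is known for the graph isomorphism problem. Babai \cite{Bab16} solved it in quasipolynomial time, and a recent preprint \cite{HJ26} gives the bound $n^{O(\log n)}$. Polynomial bounds are known for restricted classes, and they mostly come from two sources: the permutation group algorithms of Luks \cite{Luk82}, and isomorphism-invariant decompositions.

For sparse graphs these methods reach very far. Bodlaender \cite{Bod90} handled graphs of bounded tree width, or equivalently, graphs that exclude a planar minor. Lokshtanov, Pilipczuk, Pilipczuk, and Saurabh \cite{LPPS17} made this fixed-parameter tractable. Grohe, Neuen, Schweitzer, and Wiebking \cite{GNSW18} improved their running time by attaching a group with restricted composition factors to each piece of an invariant decomposition. Planarity of the excluded graph is not needed for polynomial time: Ponomarenko \cite{Pon91} gave an algorithm for every excluded minor. His theorem has since been strengthened in several directions \cite{GM15,GNW23,LPPS22}.

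For dense graphs, the roles of tree width, minors, and planar graphs are played by rank width, vertex-minors, and circle graphs. A \emph{vertex-minor} is obtained by deleting vertices and by complementing the subgraph induced on the neighborhood of a vertex. Geelen, Kwon, McCarty, and Wollan \cite{GKMW23} proved that a class has bounded rank width exactly when it excludes a circle graph as a vertex-minor. For these classes, Grohe and Schweitzer \cite{GS15} found a polynomial-time isomorphism test, which Grohe and Neuen \cite{GN23} later simplified. There are also fast tests for circle graphs themselves \cite{Hsu95,KKZ22}.

So the dense analogue of Bodlaender's theorem is known. To our knowledge, the analogue of Ponomarenko's theorem has remained open. One route to it would be the structure theory proposed by Geelen (see \cite{McC21}), but that route would also require an isomorphism-invariant form of the structure.

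\subsection*{Our Results}

Our main result covers every excluded vertex-minor.

\begin{theo}\label{theo:main}
For every graph $K$ there is a polynomial-time isomorphism test for the graphs that have no vertex-minor isomorphic to $K$.
\end{theo}

The degree of the polynomial depends on $K$. We make no claim about fixed-parameter tractability or canonization.

The algorithm maintains a partition of the vertex set, together with a group that contains the action of every automorphism on the classes. It refines the partition in two ways. The first is the 2-dimensional Weisfeiler--Leman algorithm. The second applies when a matrix of common neighbors or of distances has an eigenspace of small dimension: we then split a class by projecting its vertices to that eigenspace. By Jordan's theorem on finite linear groups, this only adds non-Abelian composition factors of bounded order to the group. When neither refinement applies, we complement the adjacency between all dense pairs of classes and obtain the \emph{flipped graph}.

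The core of the paper is Theorem~\ref{theo:dec}, which says that the flipped graph is then disconnected, so that we can recurse. Suppose it were connected. In the absence of small eigenspaces, a ball whose radius is a small fraction of the diameter contains only a tiny part of each class. Hence two independent random shortest paths are unlikely to touch, however long they are. Such paths can be assembled into any prescribed induced minor of the flipped graph. Further independent copies of the paths supply spare vertices, and local complementations at these vertices undo the flips. This produces $K$ as a vertex-minor.

The decomposition also restricts the symmetries of the graphs.

\begin{theo}\label{theo:aut}
For every graph $K$ there is a number $d$ with the following property. If $G$ has no vertex-minor isomorphic to $K$, then every composition factor of $\aut(G)$ is cyclic, alternating, or of order at most $d$.
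\end{theo}

In particular, no proper vertex-minor-closed class realizes all finite groups as automorphism groups. For minor-closed classes, the latter statement is due to Babai \cite{Bab74}, and the analogue of Theorem~\ref{theo:aut} is due to Grohe, Schweitzer, and Wiebking \cite{GSW20}.

We prove both theorems under a weaker hypothesis, the exclusion of a \emph{shadow minor} (Definition~\ref{def:shadow}). This has a further consequence.

\begin{theo}\label{theo:sparse}
For every graph $X$ and every $s$, the conclusions of Theorems~\ref{theo:main} and~\ref{theo:aut} hold for the graphs that have neither $X$ as an induced minor nor $K_{s,s}$ as a subgraph.
\end{theo}

Every proper minor-closed class lies in such a class, so we obtain a short proof of Ponomarenko's theorem. The string graphs without a $K_{4,4}$ subgraph are another example. They contain subdivisions of all graphs as subgraphs and are therefore not covered by \cite{GM15}.

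Several of our tools have earlier sources. Refining a partition while maintaining a group with restricted composition factors is the strategy of \cite{Pon91,GNW23}. Small eigenspaces were used for isomorphism testing in \cite{BGM82,EP99}. Neuen \cite{Neu26} recently showed that excluding a subtournament forces such an eigenspace, and Lemma~\ref{lem:sparse} is an argument of the same kind. Flipping between color classes and passing to components appears in \cite{KSS15,GN23}. Independent random paths were used to find induced minors by Korhonen and Lokshtanov \cite{KL24}.

\subsection*{Organization of the paper}

Section~\ref{sec:prelim} fixes notation and states the results we cite. Section~\ref{sec:shadow} introduces shadow minors and relates them to vertex-minors. Section~\ref{sec:dec} proves the decomposition theorem. Section~\ref{sec:list} solves a group theoretic subproblem, which Section~\ref{sec:alg} uses to build the isomorphism test. Section~\ref{sec:aut} deals with automorphism groups.

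\section{Preliminaries}\label{sec:prelim}

\paragraph{Graphs}
Graphs are finite, simple, and undirected. The adjacency matrix of $G$ is $A_G$. Two vertex sets \emph{touch} if they intersect or are joined by an edge. A \emph{geodesic} is a shortest path between its ends, so it is an induced path. The diameter $\diam(C)$ of a vertex set $C$ is the largest distance, measured in the whole graph, between two of its members. A graph $X$ is an \emph{induced minor} of $G$ if $G$ has disjoint nonempty connected \emph{branch sets} $S_v$, $v\in V(X)$, such that $S_v$ and $S_w$ touch for $v\ne w$ exactly when $vw\in E(X)$.

\paragraph{Vertex-minors}
\emph{Local complementation} at $x$ complements the subgraph induced on $N(x)$. The result is denoted by $G*x$. A \emph{vertex-minor} of $G$ is a graph obtained by local complementations and vertex deletions. \emph{Pivoting} on an edge $xy$ yields $G*x*y*x$. For distinct $u,w\notin\{x,y\}$, it adds
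\[
A_G(u,x)A_G(y,w)+A_G(u,y)A_G(x,w)
\]
modulo 2 to the entry $A_G(u,w)$; see \cite{Oum05}.

\paragraph{Coherent partitions}
Let $\CP$ be a partition of $V(G)$. The \emph{2-dimensional Weisfeiler--Leman algorithm} first colors each pair $(x,y)$ by the classes of $x$ and $y$ and by whether they are equal, adjacent, or neither. In each round it appends to the color of $(x,y)$ the multiset of all pairs consisting of the colors of $(x,z)$ and $(z,y)$, for $z\in V(G)$. It stops when no color splits. We call $\CP$ \emph{coherent} if the final color of $(x,x)$ depends only on the class of $x$. For every $\CP$, the partition given by the final colors of the pairs $(x,x)$ is a coherent refinement of $\CP$.

For coherent $\CP$, let $\CA$ be the set of real matrices that are constant on each final color. We use the following standard facts \cite{CP19}. The set $\CA$ contains $A_G$, the all-ones matrix $J$, and the diagonal indicator matrix of each class. It is closed under products, transposition, and entrywise application of functions to its members. For $M\in\CA$ and classes $C,D$, the numbers $M(x,x)$ and $\sum_{y\in D}M(x,y)$ do not depend on $x\in C$. We identify a matrix indexed by $C\times D$ with its extension by zeros.

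\paragraph{VC dimension}
The \emph{VC dimension} of $G$ is the largest size of a set $S$ such that every subset of $S$ has the form $N(x)\cap S$. A class is \emph{hereditary} if it is closed under taking induced subgraphs.

\begin{theo}[{\cite[Theorem 12]{Loz16}}]\label{theo:lozin}
A hereditary class of unbounded VC dimension contains all bipartite graphs, all split graphs, or all complements of bipartite graphs.
\end{theo}

\begin{theo}[\cite{Hau95}]\label{theo:haussler}
Let $G$ have VC dimension at most $v$, let $\emptyset\neq D\subseteq V(G)$, and let $0<\varepsilon\le1$. A family of sets $N(x)\cap D$ that pairwise differ in at least $\varepsilon|D|$ elements has at most $e(v+1)(2e/\varepsilon)^v$ members.
\end{theo}

\paragraph{Groups}
Maps act from the right. A \emph{coset} is a set $\Gamma\sigma$ of bijections between two finite sets, where $\Gamma$ is a permutation group. It is represented by $\sigma$ and generators of $\Gamma$. We also allow the empty set. Orbits, minimal block systems, pointwise stabilizers and transporters, and images and preimages under induced actions can be computed in polynomial time \cite{Ser03}.

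A group is \emph{$d$-restricted} if its non-Abelian composition factors have order at most $d$. This property is preserved under subgroups, quotients, and extensions. A coset $\Gamma\sigma$ is $d$-restricted if $\Gamma$ is. Such groups belong to Luks's class $\Gamma_d$.

\begin{theo}[\cite{Luk82,BCP82}, see \cite{Luk93}]\label{theo:luks}
Fix $d$. There is a constant $\omega$ such that every primitive $d$-restricted group of degree $b$ has order at most $b^\omega$. The intersection of a $d$-restricted coset with an arbitrary coset can be computed in polynomial time. In particular, so can the set of elements of a $d$-restricted coset that map one given string to another.
\end{theo}

Here a \emph{string} is a function on the permutation domain.

\begin{theo}[\cite{Jor78}]\label{theo:jordan}
For every $t$ there is a $d$ such that every finite group of real $t\times t$ matrices has an Abelian normal subgroup of index at most $d$.
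\end{theo}

\section{Shadows and vertex-minors}\label{sec:shadow}

Suppose that the vertices of a graph are colored and that $F$ is a symmetric $\{0,1\}$-valued function on pairs of colors. We write $F(x,y)$ for the value of $F$ on the colors of $x$ and $y$. \emph{Flipping by $F$} changes the adjacency of distinct vertices $x,y$ exactly when $F(x,y)=1$.

With arbitrarily many colors, every graph can be flipped into every other graph on the same vertices. The next definition prevents this by asking for spare vertices of each color.

\begin{defn}\label{def:shadow}
Let $N\ge1$. A graph $S$ is an \emph{$N$-shadow} of $G$ if there are disjoint sets $Y,R\subseteq V(G)$, a coloring of $Y\cup R$, and a function $F$ such that
\begin{enumerate}
\item every color occurs at least $N$ times in $R$, and
\item flipping $G[Y\cup R]$ by $F$ isolates all vertices of $R$ and turns $G[Y]$ into $S$.
\end{enumerate}
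An \emph{$N$-shadow minor} of $G$ is an induced minor of an $N$-shadow of $G$.
\end{defn}

The number of colors is not bounded. Removing flips by local complementations is a known technique, see for example \cite{BKO24}. The next lemma shows that one spare vertex per color is enough.

\begin{lem}\label{lem:unflip}
Every $1$-shadow of $G$ is a vertex-minor of $G$.
\end{lem}

\begin{proof}
Start with $G[Y\cup R]$. We modify the graph, $R$, and $F$ while keeping two invariants. First, flipping the current graph by $F$ isolates $R$ and gives $S$ on $Y$. Second, every color whose row in $F$ is nonzero occurs in $R$. By the first invariant, a vertex $x\in R$ is adjacent to $u\ne x$ exactly when $F(x,u)=1$. All arithmetic is modulo 2.

If $F(x,x)=1$ for some $x\in R$, we locally complement at $x$ and delete $x$. The first invariant then holds for
\[
F'(u,w)=F(u,w)+F(u,x)F(x,w),
\]
and the row of the color of $x$ is zero in $F'$.

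Otherwise $F$ has zero diagonal. If $F\ne0$, there are $x,y\in R$ with $F(x,y)=1$. We pivot on the edge $xy$ and delete $x$ and $y$. The first invariant then holds for
\[
F'(u,w)=F(u,w)+F(u,x)F(y,w)+F(u,y)F(x,w),
\]
and the rows of the colors of $x$ and $y$ are zero in $F'$.

In both cases zero rows stay zero, so the second invariant is preserved. Eventually $F=0$, and deleting the rest of $R$ leaves $S$.
\end{proof}

The following lemma combines standard reductions.

\begin{lem}\label{lem:induced}
For every graph $K$ there is a graph $X$ such that every graph with $X$ as an induced minor has $K$ as a vertex-minor.
\end{lem}

\begin{proof}
Suppose that a vertex $v$ has degree at least 4. Attach a new path $v,x,y$ and move two of the old edges at $v$ to $y$. Pivoting on $xy$ and deleting $x,y$ restores the old graph. By repeating this, and adding a pendant neighbor to each isolated vertex, we find a graph $X_0$ with all degrees in $\{1,2,3\}$ that has $K$ as a vertex-minor. Let $X$ arise from $X_0$ by subdividing every edge four times.

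Consider a graph with branch sets for $X$. For each edge $vw$ of $X_0$, take a shortest path from $S_v$ to $S_w$ through the branch sets of the four subdividing vertices. Its interior is an induced path $p_1,\dots,p_m$ with $m\ge4$. Among these vertices, only $p_1$ has neighbors in $S_v$, and only $p_m$ has neighbors in $S_w$. Call $p_1$ a \emph{port} of $v$ and $p_m$ a port of $w$. Delete everything except these paths and the sets $S_v$, $v\in V(X_0)$. Let $T_v$ be the connected subgraph induced by $S_v$ and the ports of $v$.

For any vertex $z$ of a connected graph $T$, one of $T-z$ and $(T*z)-z$ is connected. Indeed, if $T-z$ is disconnected, then neighbors of $z$ in different components become adjacent in $T*z$. So $N(z)$ becomes connected, and every other vertex still reaches $N(z)$.

We use this to remove the vertices of $S_v$ one by one, keeping $T_v$ connected. These vertices have no neighbors outside $T_v$, so nothing else changes. In the end $T_v$ consists of at most three ports, and each port has exactly one neighbor outside $T_v$. If $T_v$ is a triangle $abc$, we locally complement at $a$ and delete $a$. This removes the edge $bc$ and joins the outer neighbor of $a$ to $b$ and $c$.

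The graph is now a subdivision of $X_0$. Each subdividing vertex can be suppressed by locally complementing at it and deleting it.
\end{proof}

\begin{lem}\label{lem:classes}
\begin{enumerate}
\item For every $K$ there is an $X$ such that no graph without $K$ as a vertex-minor has $X$ as a $1$-shadow minor.
\item If $G$ has neither $X$ as an induced minor nor $K_{s,s}$ as a subgraph, then $X$ is not a $2s$-shadow minor of $G$.
\item For all $X$ and $N$, the graphs without $X$ as an $N$-shadow minor form a hereditary class of bounded VC dimension.
\end{enumerate}
\end{lem}

\begin{proof}
The first statement follows from Lemmas~\ref{lem:unflip} and~\ref{lem:induced}. In the second, a nonzero value of $F$ would give a $K_{s,s}$ inside $R$. So every $2s$-shadow is an induced subgraph.

The class in the third statement is hereditary by definition. Subdivide every edge of $X$ once, and add $N$ isolated vertices to each side of the resulting bipartite graph. Turning zero, one, or two sides into cliques gives a bipartite graph, a split graph, and the complement of a bipartite graph. All three have $X$ as an $N$-shadow minor, so Theorem~\ref{theo:lozin} applies.
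\end{proof}

\section{Decomposing stable partitions}\label{sec:dec}

Let $\CP$ be a coherent partition of $V(G)$. For classes $C,D$, possibly equal, let $A_{CD}$ be the $C\times D$ block of $A_G$. The \emph{density} of $(C,D)$ is the fraction of ones in this block. Put $F(C,D)=1$ if the density exceeds $1/2$, and $F(C,D)=0$ otherwise. The \emph{flipped graph} $H$ is obtained by flipping $G$ by $F$. Throughout this section, distances, balls, paths, and touching refer to $H$.

The matrix $A_H$ lies in $\CA$, and hence so does the indicator matrix of the pairs at any given distance. A vertex that forms a class by itself is adjacent in $G$ to all or none of the vertices in each other class. It is therefore isolated in $H$.

\begin{defn}
The \emph{test matrices} of a class $C$ are the following matrices indexed by $C\times C$:
\begin{enumerate}
\item $A_{CD}A_{CD}^{\mathsf T}$ for each class $D$, and
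\item for each $0\le r\le|V(G)|$, the indicator matrix $B_{C,r}$ of the pairs at distance at most $r$.
\end{enumerate}
They are symmetric and have constant row sums, so they act on the space $\mathbf 1^\perp\subseteq\mathbb R^C$ of vectors with sum zero. A coherent partition is \emph{$t$-stable} if every eigenspace of every test matrix on this space has dimension greater than $t$.
\end{defn}

Since $B_{C,0}$ is the identity, every class of a $t$-stable partition is a singleton or has more than $t$ elements. Stability has two further consequences.

\begin{lem}\label{lem:sparse}
Let $G$ have VC dimension at most $v$, let $0<\delta<1/2$, and let $\CP$ be $t$-stable with $t>4e(v+1)(4e/\delta)^v$. Then every vertex has at most $\delta|D|$ neighbors in $H$ in each class $D$.
\end{lem}

\begin{proof}
The blocks $A_{CD}$ have constant row and column sums. So it suffices to show that the density $\rho$ of $(C,D)$ is at most $\delta$ or at least $1-\delta$. Suppose not, and put $\sigma=\rho(1-\rho)\ge\delta/2$. The matrix
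\[
M=\frac1{|D|}(A_{CD}-\rho J)(A_{CD}-\rho J)^{\mathsf T}
\]
is positive semidefinite and has diagonal entries $\sigma$. It annihilates $\mathbf 1$ and agrees with $A_{CD}A_{CD}^{\mathsf T}/|D|$ on $\mathbf 1^\perp$. Thus each of its nonzero eigenvalues has multiplicity greater than $t$, which gives
\[
\tr(M^2)\le\frac{\tr(M)^2}{t}=\frac{\sigma^2|C|^2}{t}.
\]
The diagonal of $M^2$ is constant, so $\sum_yM(x,y)^2\le\sigma^2|C|/t$ for each $x\in C$. Hence each row has at most $4|C|/t$ entries that are at least $\sigma/2$.

We can therefore greedily choose at least $t/4$ vertices of $C$ such that $M(x,y)<\sigma/2$ for any two of them. The sets $N_G(x)\cap D$ and $N_G(y)\cap D$ then differ in
\[
|D|\,\bigl(2\sigma-2M(x,y)\bigr)>\sigma|D|\ge\delta|D|/2
\]
elements. This contradicts Theorem~\ref{theo:haussler}.
\end{proof}

\begin{lem}\label{lem:balls}
Let $\CP$ be $t$-stable, let $C$ be a class of finite diameter, and let $6r<\diam(C)$. Then every ball of radius $r$ contains at most $t^{-1/3}|C|$ vertices of $C$.
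\end{lem}

\begin{proof}
Let $B=B_{C,2r}$, and let $\beta|C|$ be its row sum. The vertices of $C$ in a ball of radius $r$ are pairwise at distance at most $2r$. So it suffices to show $\beta\le t^{-1/3}$.

Let $\mu$ be the largest absolute value of an eigenvalue of $B$ on $\mathbf 1^\perp$. By stability, $t\mu^2\le\tr(B^2)=\beta|C|^2$. The matrix $B-\beta J$ has operator norm $\mu$, and the columns of $B$ have squared length $\beta|C|$. Hence, for all $x,y\in C$,
\[
B^3(x,y)\ge\beta(\beta|C|)^2-\mu\beta|C|\ge\beta|C|^2\bigl(\beta^2-\sqrt{\beta/t}\bigr).
\]
If $\beta^3>1/t$, then all entries of $B^3$ are positive. This means $\diam(C)\le6r$, a contradiction.
\end{proof}

We can now prove the decomposition theorem.

\begin{theo}\label{theo:dec}
For every graph $X$ and every $N$ there is a $t$ with the following property. If $G$ does not have $X$ as an $N$-shadow minor and $\CP$ is $t$-stable, then no class with more than one vertex is contained in a component of $H$. In particular, $H$ is disconnected whenever $|V(G)|>1$.
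\end{theo}

\begin{proof}
By enlarging $X$, we may assume that it has $m\ge1$ edges and no isolated vertices. Put
\[
L=3m(2N+1),\qquad\delta=\frac1{1000L^2}.
\]
By Lemma~\ref{lem:classes}, the VC dimension of $G$ is bounded in terms of $X$ and $N$. Choose $t\ge\delta^{-3}$ so large that Lemma~\ref{lem:sparse} applies.

Suppose that a component $Z$ of $H$ contains a class $C_0$ with more than one vertex. If a class $D$ meets $Z$, then by coherence every vertex of $D$ has a path to $C_0$. So $Z$ is a union of classes. None of them is a singleton, because singletons are isolated. Let $C\subseteq Z$ be a class of minimum diameter $\Delta$. We show that $X$ is an $N$-shadow minor of $G$.

\begin{description}
\step{1} \emph{Balls are small.} Let $r=\max\{1,\lfloor(\Delta-1)/6\rfloor\}$. We claim that
\begin{equation}\label{eq:ball}
|\{y\in D\mid\dist(x,y)\le r\}|\le2\delta|D|
\end{equation}
for every vertex $x$ and every class $D\subseteq Z$. If $\Delta\ge7$, then $6r<\Delta\le\diam(D)$, and Lemma~\ref{lem:balls} applies. Otherwise $r=1$. By Lemma~\ref{lem:sparse}, the left side is then at most $\delta|D|+1\le2\delta|D|$.

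\step{2} \emph{Random geodesics are evenly spread.} A \emph{random geodesic} is obtained by choosing $u,u'\in C$ independently and uniformly, and then a uniform geodesic from $u$ to $u'$. It has length at most $\Delta$. Its \emph{trace} is the sequence of the classes of its vertices. We claim that, conditioned on the trace $(D_0,\dots,D_\ell)$, the vertex in position $i$ is uniform in $D_i$.

For $u,u'\in C$ at distance $\ell$, let $W(u,u')=1/(|C|^2A_H^\ell(u,u'))$, and let all other entries of $W$ be zero. Let $P(u,z)$ count the walks from $u$ to $z$ with trace $(D_0,\dots,D_i)$. Let $Q(z,u')$ count the walks from $z$ to $u'$ with trace $(D_i,\dots,D_\ell)$. All three matrices lie in $\CA$. A walk of length $\ell$ between vertices at distance $\ell$ is a geodesic. So the probability of having the given trace and the vertex $z$ in position $i$ is
\[
\sum_{u,u'}P(u,z)\,W(u,u')\,Q(z,u')=(P^{\mathsf T}WQ^{\mathsf T})(z,z).
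\]
This does not depend on $z\in D_i$, which proves the claim.

\step{3} \emph{Random geodesics rarely touch.} Fix a path $\gamma'$ of length at most $\Delta$, and let $\gamma$ be a random geodesic conditioned on some trace. We claim that
\begin{equation}\label{eq:touch}
\Pr[\gamma\text{ touches }\gamma']\le722\,\delta.
\end{equation}
Let $s=\lfloor(r-1)/2\rfloor$, so that $\max\{1,r-1\}\le2s+1\le r$. Both paths have at most $\Delta+1\le6r+7$ vertices. Each can therefore be cut into at most 19 subpaths with at most $2s+1$ vertices. In each subpath mark a middle vertex, using positions that depend only on the length of the path.

If the paths touch, then a marked vertex of $\gamma$ is within distance $2s+1\le r$ of a marked vertex of $\gamma'$. By Step~2 and \eqref{eq:ball}, this has probability at most $2\delta$ for each of the at most $19^2$ pairs. This proves \eqref{eq:touch}. Averaging over traces gives the same bound for an unconditioned random geodesic.

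\step{4} \emph{The shadow.} Let $X'$ arise from $X$ by subdividing every edge twice. Choose $a_v\in C$ independently and uniformly for all $v\in V(X')$. For each edge $e=vw$ of $X'$, independently choose a uniform geodesic $\gamma_e$ from $a_v$ to $a_w$. If $e$ and $f$ have no common end, then $\gamma_e$ and $\gamma_f$ are independent random geodesics. Given all these paths, choose for each $e$ another $2N$ independent random geodesics conditioned on having the trace of $\gamma_e$. We call them the \emph{copies} of $\gamma_e$.

There are $L$ paths in total, and $722\,\delta L^2<1$. By \eqref{eq:touch}, there is an outcome in which
\begin{enumerate}[label=(\alph*)]
\item $\gamma_e$ and $\gamma_f$ do not touch whenever $e$ and $f$ have no common end, and
\item no copy touches any of the other $L-1$ paths.
\end{enumerate}
Let $Y$ be the union of the paths $\gamma_e$. For each $e$, put into $R$ the vertices in even positions of $N$ of its copies, and the vertices in odd positions of the other $N$ copies. Geodesics are induced paths, so by (b) the set $R$ is disjoint from $Y$ and isolated in $H[Y\cup R]$. Every class that meets $Y\cup R$ has at least $N$ vertices in $R$. With the classes as colors, $H[Y]$ is therefore an $N$-shadow of $G$.

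\step{5} \emph{The induced minor.} For $v\in V(X)$, let $S_v$ be the union of the paths $\gamma_e$ over the edges $e$ of $X'$ at $v$. These sets are connected, and by (a) they pairwise do not touch.

Let $vw\in E(X)$, and let $e$ be the middle edge of its subdivision. The path $\gamma_e$ has one end in $S_v$ and one in $S_w$. Take a subpath from $S_v$ to $S_w$ with no inner vertex in these sets. By (a), its interior touches no $S_u$ with $u\ne v,w$, and it touches none of the interiors chosen for other edges of $X$. Add the interior to $S_v$. After doing this once for each edge of $X$, we have branch sets for $X$ in $H[Y]$.
\end{description}

This contradiction proves the first statement. If $|V(G)|>1$, then either some class has more than one vertex or all vertices are isolated in $H$. In both cases $H$ is disconnected.
\end{proof}

\section{List-Isomorphism}\label{sec:list}

To combine the results for the components of $H$, we need the elements of a group that map one list of isomorphism types to another. Many components may meet the same classes, and each may allow different permutations of these classes.

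An instance of \emph{list-isomorphism} consists of a group $\Theta\le\sym(\Omega)$, which also acts on some set of \emph{objects}, and two lists $A,B$ of objects. The objects are specified only through the \emph{transporters}
\[
T(a,b)=\{\theta\in\Theta\mid a^\theta=b\},
\]
which are given for all $a,b$ in the two lists. The task is to compute all $\theta\in\Theta$ with $A^\theta=B$ as multisets.

Our solution follows Miller's recursion for hypergraphs \cite{Mil83}. Closely related problems are treated in \cite{GNSW18,SW19}.

\begin{lem}\label{lem:list}
For fixed $d$, list-isomorphism for $d$-restricted groups can be solved in polynomial time.
\end{lem}

\begin{proof}
For $U\subseteq\Omega$, let $\Theta_U$ be the pointwise stabilizer of $U$, and let $A/U$ be the multiset of the $\Theta_U$-orbits of the members of $A$. An element $\theta$ maps $\Theta_U$-orbits to $\Theta_{U^\theta}$-orbits. We have $T(a^g,b^h)=g^{-1}T(a,b)h$ for $g,h\in\Theta$. So we can decide in polynomial time whether two translates of list members lie in the same $\Theta_U$-orbit.

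We solve a more general problem recursively. The input consists of a coset $\Lambda=\Gamma\sigma\subseteq\Theta$, disjoint $\Gamma$-invariant sets $U,W\subseteq\Omega$, and nonempty sublists $A,B$. We require that $A$ lies in a single $\Gamma$-invariant $\Theta_U$-orbit $O$ and that $B$ lies in $O^\sigma$. The output is the coset
\[
\bigl\{\theta\in\Lambda\bigm|(A/(U\cup W))^\theta=B/(U\cup W)^\sigma\bigr\}.
\]
To solve the original instance, we process the $\Theta$-orbits that meet the lists one after the other, each with $U=\emptyset$, $W=\Omega$, and the coset found so far. If an orbit meets only one list, the answer is empty.

\begin{description}
\case{$|W|=1$} The group $\Theta_{U\cup W}$ has index at most $|\Omega|$ in $\Theta_U$. So $O$ splits into at most $|\Omega|$ orbits of this group, and $\Gamma$ permutes them. The multiplicities of these orbits in $A$ and in $B^{\sigma^{-1}}$ form two strings, and we apply Theorem~\ref{theo:luks}.

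\case{$\Gamma$ is intransitive on $W$} Split $W$ into nonempty invariant sets $W_1,W_2$. First solve the problem with $W_1$ in place of $W$. If the result $\Lambda_1$ is empty, we are done.

Otherwise let $O_1,\dots,O_p$ be the $\Theta_{U\cup W_1}$-orbits that meet $A$, and let $O_1',\dots,O_p'$ be their images under some element of $\Lambda_1$. They partition the lists into sublists $A_i$ and $B_j$. For all $i,j$, recurse on the elements of $\Lambda_1$ that map $O_i$ to $O_j'$, the sets $U\cup W_1$ and $W_2$, and the lists $A_i,B_j$. Call the result $\Lambda_{ij}$. We need those $\theta\in\Lambda_1$ that lie in $\Lambda_{ij}$ whenever $O_i^\theta=O_j'$.

By definition, $\Lambda_{ij}\Lambda_{i'j}^{-1}\Lambda_{i'j'}\subseteq\Lambda_{ij'}$. Hence the maps
\[
(i,x)\mapsto(i^\pi,x^{\theta_i}),\qquad\pi\in\sym(p),\quad\theta_i\in\Lambda_{i,i^\pi},
\]
form a coset on $\{1,\dots,p\}\times\Omega$. If it is nonempty, its group is a direct product of wreath products, and generators can be read off from the $\Lambda_{ij}$. The coset $\Lambda_1$ acts on the same set, through the orbits in the first coordinate and through $\Omega$ in the second. We intersect the two cosets using Theorem~\ref{theo:luks}.

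\case{$\Gamma$ is transitive on $W$ and $|W|>1$} Take a minimal block system, with $b>1$ blocks. The kernel of the primitive action on the blocks has index at most $b^\omega$ in $\Gamma$. We treat its cosets in $\Lambda$ separately and return the union of the results. For each of them, all blocks are invariant, and the previous case splits $W$ into orbits of size at most $|W|/b$.
\end{description}

Fix one position in each list, and count the calls that contain both. In the second case, the pair takes part in one call for $W_1$ and at most one call for $W_2$. The third case leads to at most $b^\omega$ instances whose orbits have size at most $|W|/b$. These are the recurrences of Luks's algorithm, and they bound the count by a polynomial in $|\Omega|$. Every call contains such a pair and does polynomial work outside the recursion.
\end{proof}

\section{The isomorphism algorithm}\label{sec:alg}

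We first show how to reach a stable partition without losing control of the group.

\begin{lem}\label{lem:refine}
For every $t$ there are a number $d$ and a polynomial-time algorithm for the following task. Given graphs $G,G'$ with vertex partitions $\CP,\CP'$ and a $d$-restricted coset $\Lambda$ of bijections $\CP\to\CP'$, compute $t$-stable refinements $\CQ,\CQ'$ and a $d$-restricted coset $\Lambda^*$ of bijections $\CQ\to\CQ'$ such that
\begin{enumerate}
\item every element of $\Lambda^*$ induces an element of $\Lambda$, and
\item every isomorphism $G\to G'$ that induces an element of $\Lambda$ also induces an element of $\Lambda^*$.
\end{enumerate}
\end{lem}

\begin{proof}
Take $d$ from Theorem~\ref{theo:jordan}. We repeatedly use the following \emph{update}. Suppose that each graph comes with a polynomial-size set of new items, and that the items are described by distinct strings over a polynomial-size domain on which the current coset acts. Identify the two domains by one element of the coset. Theorem~\ref{theo:luks} yields the transporters between the strings. Lemma~\ref{lem:list} then yields the subcoset that maps the first set of strings onto the second. This subcoset acts on the new items and is still $d$-restricted.

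We alternate two steps until the partitions are $t$-stable.

\begin{description}
\step{1} Run the Weisfeiler--Leman algorithm on both graphs. An initial color is described by two classes and one of three symbols. A color in a later round is described by an old color and a multiset of pairs of old colors. We perform an update for the initial colors and after each round. At the end the coset acts on the diagonal colors, which are the classes of a coherent partition.

\step{2} The test matrices are indexed by pairs $i=(C,D)$ and $i=(C,r)$, so the coset acts on their indices. Suppose that matrix $i$ has an eigenspace in $\mathbf 1^\perp$ of dimension at most $t$. Among these eigenspaces, take the one with the largest eigenvalue. For $x\in C$, let $p_i(x)$ be the orthogonal projection to it of the unit vector at $x$, and put $Y_i=\{p_i(x)\mid x\in C\}$. The vectors $p_i(x)$ span the eigenspace and sum to zero, so $|Y_i|\ge2$. For all other indices put $Y_i=\emptyset$. Define the sets $Y_j'$ for $G'$ in the same way.

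The inner products $\langle p_i(x),p_i(y)\rangle$ are the entries of the projection matrix. They lie in the number field generated by the eigenvalue, and can be computed and compared exactly in polynomial time (using \cite{LLL82}). A bijection between two of our point sets that preserves inner products is determined by the images of a basis. So we can list all these \emph{isometries} in time $n^{O(t)}$, where $n$ bounds the number of vertices.

Using Theorem~\ref{theo:luks}, restrict the coset to the elements $\lambda$ for which $Y_i$ is isometric to $Y'_{i^\lambda}$ for all $i$. Then enlarge its domain by the disjoint union of the sets $Y_i$, extending each $\lambda$ by all choices of isometries $Y_i\to Y'_{i^\lambda}$. The new group is an extension of the previous one by a direct product of finite groups of real matrices of dimension at most $t$. By Theorem~\ref{theo:jordan}, it is $d$-restricted.

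Finally, split the classes so that two vertices stay together only if they have the same image under every $p_i$ defined on their class. A new class is described by its old class and these images, that is, by a subset of the enlarged domain. One more update gives the action on the new classes.
\end{description}

Whenever Step~2 finds an eigenspace, it splits a class. So there are at most $n$ iterations. If the coset becomes empty, we finish refining each graph on its own. Property~1 holds because the description of each new class determines its old class. Property~2 holds because an isomorphism that respects the partitions carries every color, test matrix, and point set of $G$ to the corresponding one of $G'$.
\end{proof}

By Lemma~\ref{lem:classes}, the next theorem implies Theorem~\ref{theo:main} and the algorithmic part of Theorem~\ref{theo:sparse}.

\begin{theo}\label{theo:alg}
For every graph $X$ and every $N$, there is a polynomial-time isomorphism test for the graphs that do not have $X$ as an $N$-shadow minor.
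\end{theo}

\begin{proof}
Take $t$ from Theorem~\ref{theo:dec} and $d$ from Lemma~\ref{lem:refine}. We describe a recursive algorithm. Its input consists of two graphs $G,G'$ from the class, vertex partitions $\CP,\CP'$, and a $d$-restricted coset $\Lambda$ of bijections $\CP\to\CP'$. Its output is the coset of those elements of $\Lambda$ that are induced by isomorphisms $G\to G'$. In the initial call, each partition has one class. If the graphs differ in size we return $\emptyset$, and if both have one vertex we return $\Lambda$.

\begin{description}
\step{1} Compute $\CQ,\CQ'$, and $\Lambda^*$ by Lemma~\ref{lem:refine}. Let $F,F'$ be the associated flip functions and $H,H'$ the flipped graphs. Restrict $\Lambda^*$ to the elements that map $F$ to $F'$, viewing these functions as strings on pairs of classes.

\step{2} For a component $Z$ of $H$ or $H'$, let $\supp(Z)$ be the set of classes that meet $Z$. For each pair of components $Z$ of $H$ and $Z'$ of $H'$, compute the subcoset of $\Lambda^*$ that maps $\supp(Z)$ onto $\supp(Z')$. Recurse on $G[Z]$ and $G'[Z']$, with the induced partitions and the restriction of this subcoset to $\supp(Z)$. Let $T(Z,Z')$ be the preimage of the result in the subcoset.

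\step{3} Return $\emptyset$ if some component of $H$ or $H'$ belongs to no pair with $T(Z,Z')\ne\emptyset$. Otherwise identify $\CQ'$ with $\CQ$ by an element of $\Lambda^*$, so that $\Lambda^*$ becomes a group $\Theta$.

As objects, take the isomorphism types of graphs whose vertices are colored by elements of $\CQ$. The group $\Theta$ acts on them by renaming the colors. The graphs $G[Z]$ and $G'[Z']$ give two lists of objects, and the cosets $T(Z,Z')$ are the transporters from the first list to the second. The transporter from $G[Z_1]$ to $G[Z_2]$ is $T(Z_1,Z')T(Z_2,Z')^{-1}$ for any $Z'$ with $T(Z_1,Z')\ne\emptyset$. The remaining transporters are obtained in the same way or by inversion.

Apply Lemma~\ref{lem:list}, and return the bijections $\CP\to\CP'$ induced by its result.
\end{description}

\noindent(\textit{Correctness.})
The class is hereditary, so the recursive calls are valid. By Lemma~\ref{lem:refine}, the required output is induced by those $\lambda\in\Lambda^*$ that come from isomorphisms $G\to G'$. Every such $\lambda$ maps $F$ to $F'$.

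Now fix $\lambda\in\Lambda^*$ that maps $F$ to $F'$. A vertex map that sends each class $C$ into $C^\lambda$ preserves adjacency and non-adjacency in $G$ exactly when it does so in $H$. So $\lambda$ comes from an isomorphism $G\to G'$ exactly when it comes from an isomorphism $H\to H'$. This holds exactly when the components can be matched so that $\lambda\in T(Z,Z')$ for all matched pairs. Step~3 computes the set of these $\lambda$.

\smallskip
\noindent(\textit{Running time.})
By Theorem~\ref{theo:dec}, every component in Step~2 is a proper subset of the vertex set. So the recursion has depth at most $n$, the number of vertices of the input graphs. At each depth, a pair consisting of one vertex from each input graph occurs in at most one call. Hence there are at most $n^3$ calls. All cosets that are passed on are $d$-restricted for the same $d$. By Theorem~\ref{theo:luks} and Lemmas~\ref{lem:list} and~\ref{lem:refine}, each call takes polynomial time outside the recursion.
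\end{proof}

\section{Automorphism groups}\label{sec:aut}

For a partition $\CP$, let $\aut(G,\CP)$ be the group of automorphisms that map each class to itself. By Lemma~\ref{lem:classes}, the following theorem implies Theorem~\ref{theo:aut} and the remaining part of Theorem~\ref{theo:sparse}.

\begin{theo}
For every graph $X$ and every $N$ there is a $d$ with the following property. If $G$ does not have $X$ as an $N$-shadow minor and $\CP$ is any vertex partition, then every composition factor of $\aut(G,\CP)$ is cyclic, alternating, or of order at most $d$.
\end{theo}

\begin{proof}
Take $t$ from Theorem~\ref{theo:dec} and $d$ from Lemma~\ref{lem:refine}. We use induction on $|V(G)|$; the case of one vertex is trivial.

Apply Lemma~\ref{lem:refine} with $G'=G$, $\CP'=\CP$, and the trivial group $\Lambda$. We obtain a $t$-stable refinement $\CQ$ on whose classes $\aut(G,\CP)$ acts as a $d$-restricted group. The kernel of this action is $\aut(G,\CQ)=\aut(H,\CQ)$, where $H$ is the flipped graph.

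Sort the components of $H$ by their class-preserving isomorphism type. If $Z_1,\dots,Z_p$ represent the types and $m_1,\dots,m_p$ are their multiplicities, then
\[
\aut(H,\CQ)\cong\prod_{i=1}^p\aut\bigl(G[Z_i],\CQ|_{Z_i}\bigr)\wr\sym(m_i).
\]
By Theorem~\ref{theo:dec}, each $Z_i$ is a proper subset of $V(G)$, so the induction hypothesis applies to $G[Z_i]$. The symmetric groups contribute only cyclic and alternating composition factors.
\end{proof}

\end{document}
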